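\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\usepackage[margin=1.0in]{geometry}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}[mydef]{Remark}
\theoremstyle{plain}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ch}{\mathrm{ch}}

\title{On quantum connections and Siegel's $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed monotone symplectic manifold. We prove that the fundamental solution of its quantum connection is built from $E$-functions, and that the Laplace transform of the connection has a full set of solutions built from $G$-functions. This is the arithmetic behaviour predicted by mirror symmetry. Both statements follow from a sharp bound on the denominators of two-point descendant Gromov--Witten invariants, valid at every prime. The method resembles the comparison between $S^1$- and $\Z/p$-equivariant curve counts in \cite{Che1}, but works in $K$-theory and for all finite cyclic subgroups at once. The main steps are: 1) a dimension estimate for stable maps with cyclic symmetry, 2) a bound on the poles of an $S^1$-equivariant index at roots of unity, and 3) a comparison of that index with the quantum connection.
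\end{abstract}

\section{Introduction}
1.1. \textbf{Background}. Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ with $[\omega]=c_1:=c_1(TM)$. For $d\in H_2(M;\Z)$ put $|d|=\int_dc_1$. Let $*_x$ be the small quantum product on $H=H^*(M;\Q)$, in which a curve of class $d$ has weight $x^{|d|}$, and let $c\in\mathrm{End}(H)$ be cup product with $c_1$. The \emph{quantum connection} $x\partial_x+c_1*_x$ has a fundamental solution $\Pi(x)x^{-c}$, where $\Pi=1+\Pi_1x+\Pi_2x^2+\cdots$ is uniquely determined by
\begin{equation}\label{eq:Pi}
x\partial_x\Pi+(c_1*_x)\Pi=\Pi c.
\end{equation}
Solving for $\Pi_m$ requires inverting $m+\mathrm{ad}(c)$. The recursion therefore only bounds the denominator of $\Pi_m$ by $(m!)^{2n+1}$.

Mirror symmetry suggests that essentially one factorial is enough. Put $K=c_1*_1$, and let $\mu$ act on $H^r$ by $\lfloor r/2\rfloor$. The gauge transformation $x^\mu$ followed by a Laplace transform turns the quantum connection into the \emph{regularized quantum differential equation}
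\begin{equation}\label{eq:reg}
(1+yK)\,y\partial_yv=(\mu-yK)v.
\end{equation}
For Fano manifolds this equation is expected to come from the periods of a mirror family, cf.\ \cite{Gol}, \cite{CCGGK}. Equations of geometric origin have solutions of a very special arithmetic kind \cite{And1}, and the Bombieri--Dwork conjecture says that they are characterized by this.

\begin{mydef}
Let $f_0,f_1,\ldots$ be rational numbers such that $|f_m|$ and the common denominator of $f_0,\ldots,f_m$ are at most $C^{m+1}$, for some $C$. The series $\sum f_my^m$ is a \emph{$G$-function}, and $\sum f_mx^m/m!$ is an \emph{$E$-function}, if it satisfies a nonzero linear differential equation with polynomial coefficients.
\end{mydef}

The problem we consider is whether the entries of $\Pi$ are always $E$-functions, and whether \eqref{eq:reg} is always solved by $G$-functions. The earlier results that we know of are of three kinds.
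\begin{itemize}
\item When a mirror theorem gives the solutions explicitly, as for toric Fano manifolds, the denominators can be read off from the formulae.
\item One entry, the quantum period, counts curves with a local tangency constraint, and this controls its denominators \cite{Ton}, \cite{MS}. The theorems of Chudnovsky and Andr\'e \cite{And1}, \cite{And2} then apply to the part of the connection generated by this entry. They give no information on the other constituents.
\item For general $M$, Chen \cite{Che3} proved that the quantum connection has unramified exponential type at infinity, with quasi-unipotent regularized monodromy; see also \cite{PS1}, \cite{Che2}, \cite{PS2}. This is a consequence of the $E$-function property (Remark \ref{rmk:andre}). It is obtained from the reduction of the connection mod $p$, and does not bound denominators. Bai, Pomerleano and Seidel \cite{BPS} conjecture that the connection has overconvergent $p$-adic Frobenius structures, which would control the $p$-adic size of $\Pi_m$. They prove this for toric Fano manifolds and Grassmannians.
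\end{itemize}

1.2. \textbf{Denominators of two-point descendants}. Let $\Lambda^r\subset H^r(M;\Q)$ be the set of classes $a$ for which there is $A\in K^*(M)$ with $\ch(A)=a+(\text{terms of higher degree})$. This is a lattice of full rank. It equals $H^r(M;\Z)$ if the integral cohomology of $M$ is torsion free \cite{AH}. Write $\ell_m=\mathrm{lcm}(1,\ldots,m)$, and let $\langle\tau_j(a),b\rangle_d$ be the genus zero two-point Gromov--Witten invariant with $\psi^j$ inserted at the first point. Our results are as follows.

\begin{thm}\label{thm:int}
Let $a\in\Lambda^r$, $b\in\Lambda^{r'}$, $j\geq0$ and $m=|d|\geq1$. Then
\begin{equation}\label{eq:int}
m!\;\ell_m^{\lfloor n-r/2\rfloor}\,\langle\tau_j(a),b\rangle_d\in\Z.
\end{equation}
\end{thm}
The exponent of $\ell_m$ cannot be lowered, already for $\C P^n$ (Remark \ref{rmk:sharp}).

\begin{thm}\label{thm:E}
For every closed monotone symplectic manifold:
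\begin{enumerate}[label=\arabic*)]
\item all entries of $\Pi$ and $\Pi^{-1}$ are $E$-functions;
\item equation \eqref{eq:reg} has a fundamental solution $Y(y)y^{-c}$ in which all entries of $Y$ are $G$-functions.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
1) For every prime $p$, the series $\Pi^{\pm1}$ converge for $|x|_p<p^{-1/(p-1)}$. In particular, all the Frobenius structures considered in \cite{BPS} converge on the open unit disc.

2) Let $\xi\neq0$ be an algebraic number. Every polynomial relation over $\overline\Q$ among the entries of $\Pi(\xi)$ is the specialization of a polynomial relation over $\overline\Q[x]$ among the entries of $\Pi(x)$.
\end{cor}
For general $M$, the radius of convergence obtained in \cite{BPS} is $p^{(1-2n)/(p-1)}$. We do not prove their overconvergence conjecture, nor that \eqref{eq:reg} is of geometric origin.

\begin{rmk}
Our argument has a parallel in \cite{Che1}, where a $\Z/p$-equivariant curve count, defined from $p$-fold symmetric configurations, is the restriction of an $S^1$-equivariant one. The two are related by a Gysin sequence, and through it the finite symmetry constrains the connection in characteristic $0$. Our setting differs in two ways.
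\begin{itemize}
\item In cohomology, the Euler class of $B\Z/k\to BS^1$ is $kt$, so restriction to $\Z/p$ only retains information mod $p$. In $K$-theory the Gysin sequence is
\[
0\to\Z[q^{\pm1}]\xrightarrow{1-q^k}\Z[q^{\pm1}]\to R(\Z/k)\to0.
\]
Each $\Z/k$ is now visible in characteristic $0$, at the $k$-th roots of unity, and all $k$ can be treated together. The factor $m!$ in \eqref{eq:int} is the leading coefficient at $q=1$ of the product of Euler classes $(1-q)\cdots(1-q^m)$.
\item A stable map fixed by $\Z/k$ need only be $k$-fold symmetric near the first marked point. The space of such maps can have almost the full dimension. We therefore have to split off the symmetric part at the level of virtual classes.
\end{itemize}
\end{rmk}

The proof has three steps.
\begin{enumerate}[label=\arabic*)]
\item We bound the virtual dimension of the space of stable maps with an automorphism in terms of the area of the quotient curve.
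\item We form an $S^1$-equivariant index $f(q)\in\Z[[q]]$, whose leading coefficient at $q=1$ is a descendant invariant. By 1), its pole at a primitive $k$-th root of unity, $k\geq2$, has order at most $m/k+n$. Clearing these poles gives Theorem \ref{thm:int}.
\item Givental's formula identifies descendant invariants with the entries of $\Pi^{\pm1}$.
\end{enumerate}
For projective targets, the decomposition of a symmetric curve into a stem and a tail, and its relation to poles at roots of unity, are due to Givental and Tonita \cite{GT}, whose description of the poles is much more precise than ours. The passage from $K$-theory to cohomology at $q=1$ is proved for weak Fano manifolds by Milanov and Roquefeuil \cite{MR}. Chou \cite{Chou} uses the same circle of ideas to obtain Gopakumar--Vafa type integrality.

Section 2 sets up global Kuranishi charts. Sections 3, 4 and 5 carry out the three steps. Appendix A proves the splitting property of charts in the form that we use.

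\section{Global Kuranishi charts and their inertia}
2.1. \textbf{Charts}. Following \cite{AMS1}, a \emph{chart} is a tuple $\cK=(G,\cT,E,s)$. Here $G$ is a compact Lie group acting locally linearly and with finite stabilizers on a topological manifold $\cT$, $E$ is a $G$-vector bundle, and $s$ is an equivariant section with compact zero set. The \emph{footprint} is $Z=s^{-1}(0)/G$. The virtual dimension $\dim\cT-\dim G-\mathrm{rank}\,E$ is a locally constant function on $Z$. If $\cK$ is oriented, integration of the Thom class of $E$ over the orbifold $\cT/G$ gives a functional $\int_\cK$ on \v Cech cohomology $\check H^*(Z;\C)$. It vanishes outside the virtual dimension.

We call two charts \emph{equivalent} if they are related by the following moves.
\begin{itemize}
\item Replace $\cT$ by an invariant neighbourhood of $s^{-1}(0)$.
\item If $G=G_1\times G_2$ and $G_2$ acts freely, divide by $G_2$.
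\item Suppose $E=E_1\oplus E_2$, and that near each zero $y$ of $s$ the component $s_2$ is $G_y$-equivariantly homeomorphic to a linear surjection. Replace $\cK$ by $(G,s_2^{-1}(0),E_1,s_1)$.
\end{itemize}
The last move includes undoing a stabilization. The moves preserve the footprint and the stabilizers. They preserve $\int_\cK$ up to a locally constant sign, which depends on the orientations.

The \emph{inertia} of $\cK$ is the chart $I\cK=(G,I\cT,E^{\mathrm{fix}},s)$, where $I\cT=\{(y,g)\in\cT\times G:gy=y\}$ and the fibre of $E^{\mathrm{fix}}$ at $(y,g)$ is $E_y^g$. Its virtual dimension at $(y,g)$ is
\begin{equation}\label{eq:vdim}
\dim_y\cT^g-\dim\mathfrak g^g-\dim E_y^g.
\end{equation}
Each move for $\cK$ induces a move of the same kind for $I\cK$. For the third move, this holds because an equivariant linear surjection is surjective on fixed vectors.

Suppose $\cK',\cK''$ have invariant maps to $M$, one of which is, locally and equivariantly for the stabilizers, a projection. Then there is a fibre product chart $\cK'\times_M\cK''$, and its inertia is $I\cK'\times_MI\cK''$.

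\begin{lemma}\label{lem:vanish}
Let $\cK',\cK''$ be as above and oriented, with footprints $Z',Z''$. Let $\eta\in\check H^*(Z')$ have degree larger than the virtual dimension at every point of $Z'$. Then $\int_{\cK'\times_M\cK''}\eta\,\theta=0$ for all $\theta\in\check H^*(Z'\times_MZ'')$.
\end{lemma}
\emph{Proof}. Extend $\theta$ to a neighbourhood of $Z'\times_MZ''$ in $Z'\times Z''$. Its product with the Thom class of the diagonal of $M$ extends by zero to a class $\tilde\theta$ on $Z'\times Z''$. The integral is $\int_{\cK'\times\cK''}\eta\,\tilde\theta$. By the K\"unneth formula this is a sum of products, and the factor $\int_{\cK'}$ of each vanishes for degree reasons.\qed

2.2. \textbf{The index}. Suppose $\cK$ is smooth and \emph{stably complex}, meaning that $T\cT-\mathfrak g-E$ has an equivariant stable complex structure. This orients $\cK$ and $I\cK$. After a stabilization we may take $E$ to be complex. For a complex $G$-vector bundle $V$ on $\cT$, let $\chi(\cK;V)$ be the index of the $\mathrm{Spin}^c$ Dirac operator of the orbifold $\cT/G$, coupled to $V$ and to the Koszul complex of $s$. That complex has compact support, so the index can be computed on the double of a compact neighbourhood of $Z$.

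\begin{thm}[Kawasaki \cite{Kaw}]\label{thm:kaw}
The integer $\chi(\cK;V)$ is given by
\begin{equation}
\chi(\cK;V)=\int_{I\cK}\Big(\sum_\zeta\zeta\,\ch(V_\zeta)\Big)\,\mathrm{Td}.
\end{equation}
Here $V_\zeta$ is the $\zeta$-eigenbundle of $g$. The class $\mathrm{Td}$ is even and independent of $V$, and its degree $0$ term is $1$ on the locus $g=1$.
\end{thm}
To pass from the formula in \cite{Kaw} to this one, factor the Koszul complex on $I\cT$ according to the eigenvalues of $g$. The factor belonging to $E^{\mathrm{fix}}$ supplies the Thom class which defines $\int_{I\cK}$. All remaining characteristic classes are collected in $\mathrm{Td}$.

2.3. \textbf{Charts for two-pointed stable maps}. We recall the construction of Abouzaid, McLean and Smith \cite{AMS1}, \cite{AMS2}; see also \cite{HS1}. Fix a compatible almost complex structure $J$ and a class $d$ with $m=|d|\geq1$.

Let $B_m\subset\overline{\mathcal M}_{0,2}(\C P^m,m)$ be the open set of stable maps whose image spans $\C P^m$. It is a smooth variety, with universal curve $\cC$ and marked points $z_1,z_2$. A line bundle on a nodal curve of genus zero is determined by its degrees on the components. Hence $B_m$ is a principal $PGL_{m+1}$-bundle over a stack of two-pointed curves whose components are labelled by degrees. As virtual representations of the stabilizer of $\beta\in B_m$, we therefore have
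\begin{equation}\label{eq:TB}
T_\beta B_m-\mathfrak{pgl}_{m+1}=\mathrm{Def}(\cC_\beta,z_1,z_2)-\mathfrak{aut}(\cC_\beta,z_1,z_2).
\end{equation}

Put $G=PU(m+1)$, and let $\cC^\circ$ be the complement of the special points. Choose a finite-dimensional representation $W$, and an equivariant linear map $\lambda$ from $W$ to compactly supported sections of $\Omega^{0,1}_{\cC^\circ/B_m}\boxtimes TM$. Let $\cT_d$ be the space of triples $(\beta,u,w)$, where $u:\cC_\beta\to M$ has class $d$, the area of $u$ on each component equals the degree of that component, and
\begin{equation}
\bar\partial_Ju+\lambda(w)|_{\mathrm{graph}(u)}=0.
\end{equation}
The bundle $\mathcal O(1)|_{\cC_\beta}$ has a Hermitian metric with Chern form $u^*\omega$, unique up to a constant. Near $w=0$, the Gram matrix of the homogeneous coordinates, formed with this metric and the measure $u^*\omega$, is positive definite. Let $h(\beta,u)\in\sqrt{-1}\,\mathfrak g$ be the trace-free part of its logarithm. Set
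\[
\cK_d=(G,\;\cT_d,\;W\oplus\sqrt{-1}\,\mathfrak g,\;(w,h)).
\]

\begin{thm}[\cite{AMS1}, \cite{AMS2}; for 3), \cite{HS2}]\label{thm:AMS}
For sufficiently large $W$, and after shrinking $\cT_d$, the following hold.
\begin{enumerate}[label=\arabic*)]
\item The linearized operator $D_u+\lambda$ is surjective, and its kernel surjects onto $T_{u(z_i)}M$ for $i=1,2$. Near a zero $y=(\beta,u,0)$ of the section, $\cT_d$ is $G_y$-equivariantly homeomorphic, over $B_m$, to an open subset of $B_m\times\ker(D_u+\lambda)$, and $\ev_1,\ev_2$ are locally projections. The footprint of $\cK_d$ is $\overline{\mathcal M}_{0,2}(M,J,d)$, and $G_y=\mathrm{Aut}(u)$.
\item After a stabilization, $\cK_d$ is smooth and stably complex.
\item The numbers $\int_{\cK_d}\ev_1^*a\;\ev_2^*b$ are the usual two-point Gromov--Witten invariants of the monotone manifold $M$.
\end{enumerate}
\end{thm}
Let $L$ be the cotangent line at $z_1$, and $\psi=c_1(L)$. The descendant invariants are
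\[
\langle\tau_j(a),b\rangle_d=\int_{\cK_d}\psi^j\,\ev_1^*a\;\ev_2^*b.
\]

Call a node \emph{separating} if $z_1$ and $z_2$ lie on different sides of it. For $0<i<m$, let $D_i\subset B_m$ be the set of curves having a separating node with total degree $i$ on the side of $z_1$. By stability this node is unique. Thus $D_i$ is a smooth invariant divisor, and its normal line is the tensor product of the two tangent lines at the node. For a class $e$ with $0<|e|<m$, let $\cK_d|_e$ be the part of $\cK_d$ over $D_{|e|}$ on which $u$ has class $e$ on the side of $z_1$.

\begin{lemma}\label{lem:split}
The oriented charts $\cK_d|_e$ and $\cK_e\times_M\cK_{d-e}$ are equivalent. On footprints and stabilizers, the equivalence cuts a stable map at the node.
\end{lemma}
This is the chart-level form of the splitting axiom. The proof is in Appendix A.

\section{Stable maps with finite cyclic symmetry}
The footprint of $I\cK_d$ consists of pairs $(u,g)$, where $u:(\Sigma,z_1,z_2)\to M$ is a stable map and $g$ is an automorphism of $u$. Let $\Gamma$ be the finite cyclic group generated by $g$. Since $\Gamma$ fixes $z_1$, it never exchanges the two branches at a node. Hence $\Sigma/\Gamma$ is again a nodal curve of genus zero, and $u$ descends to $\bar u:\Sigma/\Gamma\to M$. Write $\bar m$ for the area of $\bar u$. By monotonicity it equals the Chern number of $\bar u$, so it is a positive integer.

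\begin{mydef}
A node of $\Sigma$ is \emph{balanced} if its stabilizer in $\Gamma$ acts trivially on the tensor product of the two tangent lines. The pair $(u,g)$ is a \emph{stem of order $k$} if $g$ acts on $L$ by a primitive $k$-th root of unity and all separating nodes are balanced.
\end{mydef}

\begin{prop}\label{prop:dim}
The virtual dimension of $I\cK_d$ at $(u,g)$ is at most $2(n-1+\bar m)$.
\end{prop}
\emph{Proof}. By \eqref{eq:vdim}, \eqref{eq:TB} and Theorem \ref{thm:AMS}, this dimension is $\mathrm{ind}(D_u)^\Gamma+2\delta$, where
\[
\delta=\dim_\C\mathrm{Def}(\Sigma,z_1,z_2)^\Gamma-\dim_\C\mathfrak{aut}(\Sigma,z_1,z_2)^\Gamma.
\]
The operator $D_u$ is equivariantly homotopic to the Dolbeault operator of a holomorphic structure pulled back from $\bar u^*TM$. The invariant cohomology of the pullback is the cohomology of $\bar u^*TM$ on $\Sigma/\Gamma$. By Riemann--Roch, $\mathrm{ind}(D_u)^\Gamma=2(n+\bar m)$. It remains to show that $\delta\leq-1$.

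The virtual representation $\mathrm{Def}-\mathfrak{aut}$ is the sum of the smoothing lines of the nodes and of
\[
\bigoplus_{z\in C\text{ special}}T_zC\;-\;H^0(C,TC)
\]
over all components $C$. Call $C$ \emph{rotated} if its stabilizer acts nontrivially on it. In that case the stabilizer has two fixed points on $C$, the \emph{poles}. The special point of $C$ which leads to $z_1$ is one of them. We call the other one the \emph{outer} pole, and say that it is \emph{free} if it is not a special point.

Consider the quotient of the dual tree by $\Gamma$. Suppose it has $N$ edges, of which $N_0$ are unbalanced, and let $F$ be the number of orbits of free poles. Count the two marked points as legs. The contributions to $\delta$ are as follows.
\begin{itemize}
\item An edge contributes $1$ if it is balanced, and $0$ otherwise.
\item A non-rotated vertex of valency $v$ contributes $v-3$.
\item A rotated vertex contributes $-1$, plus the number of orbits of special points other than poles. This equals $v-2$ if the outer pole is free, and $v-3$ otherwise.
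\end{itemize}
The sum of $v-3$ over all vertices is $(2N+2)-3(N+1)=-N-1$. Therefore
\begin{equation}
\delta=-1+F-N_0,
\end{equation}
and we have to show that $F\leq N_0$.

Start from a component $C$ with a free pole and move towards $z_1$. If we meet a node, its stabilizer is that of $C$. If this node is balanced, the stabilizer also acts nontrivially on the tangent line of the next component. That component is then rotated, and the node is its outer pole. Continuing in this way, we arrive at an unbalanced node or at $z_1$.

The second outcome is impossible. It would give a chain of rotated components from $z_1$ to the free pole, joined at their poles and each preserved by $\Gamma$. The only points of $\Sigma$ fixed by $\Gamma$ would be $z_1$, the nodes of this chain and the free pole. But $z_2$ is fixed as well.

So each free pole determines an unbalanced node. The pole can be recovered from the node by following outer poles away from $z_1$. The assignment is equivariant, which gives $F\leq N_0$.\qed

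\begin{cor}\label{cor:dim}
1) If $g\neq1$, the virtual dimension of $I\cK_d$ at $(u,g)$ is at most $2(n+m-2)$.

2) If $(u,g)$ is a stem of order $k\geq2$, then $k\leq m$, and the virtual dimension is at most $2(n-1+\lfloor m/k\rfloor)$.
\end{cor}
\emph{Proof}. 1) Suppose $g$ fixes every nonconstant component pointwise. A constant component which is a leaf of the dual tree carries both marked points. So $g$ preserves all leaves, and hence all components and nodes. It then fixes three points on each constant component, which gives $g=1$. Thus for $g\neq1$ the quotient map has degree at least $2$ over some nonconstant component of $\bar u$, and $\bar m\leq m-1$.

2) Consider the chain of components joining $z_1$ to $z_2$. The element $g$ acts on the first one by a rotation of order $k$. Since the nodes of the chain are balanced, the same is true for all of them. Every other branch of $\Sigma$ is attached to the chain at a point whose orbit has $k$ elements. Hence all but finitely many $\Gamma$-orbits in $\Sigma$ have at least $k$ elements. All components have nonnegative area, so $1\leq\bar m\leq m/k$.\qed

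\section{Restriction from $S^1$ to $\Z/k$}
Fix $a,b,j,d$ as in Theorem \ref{thm:int}, and put $\kappa=\lfloor n-r/2\rfloor$. The invariant vanishes unless
\begin{equation}\label{eq:deg}
2j+r+r'=2(n+m-1),
\end{equation}
so we assume this. Choose $A,A'\in K^*(M)$, of the parities of $r$ and $r'$, whose Chern characters have leading terms $a$ and $b$. Since $r+r'$ is even, their exterior product lies in $K^0(M\times M)$. Let $V$ be its pullback by $(\ev_1,\ev_2)$, with the sign chosen so that $\ch(V)=\ev_1^*\ch(A)\,\ev_2^*\ch(A')$. Define
\begin{equation}
f(q)=\sum_{i\geq0}q^i\,\chi(\cK_d;L^{\otimes i}\otimes V)\in\Z[[q]].
\end{equation}
One can view $f$ as an equivariant index for the circle which rotates the tangent line at $z_1$. A nonzero tangent vector is fixed by $\Z/k\subset S^1$ exactly when the rotation is induced by an automorphism of the stable map. Accordingly, the behaviour of $f$ at $k$-th roots of unity is governed by $k$-fold symmetric curves.

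\begin{prop}\label{prop:poles}
The series $f$ is a rational function, and its finite poles are roots of unity.
\begin{enumerate}[label=\arabic*)]
\item The pole at $q=1$ has order at most $j+1$, and $\lim_{q\to1}(1-q)^{j+1}f(q)=\langle\tau_j(a),b\rangle_d$.
\item For $2\leq k\leq m$, the pole at a primitive $k$-th root of unity has order at most $\lfloor m/k\rfloor+\kappa$. For $k>m$ there is no such pole.
\end{enumerate}
\end{prop}

\emph{Proof of Theorem \ref{thm:int} given Proposition \ref{prop:poles}}. Let $\phi_k$ be the $k$-th cyclotomic polynomial. The rational function
\begin{equation}
P(q)=(1-q)^{j+1}f(q)\prod_{k=2}^m\phi_k(q)^{\lfloor m/k\rfloor+\kappa}
\end{equation}
has no finite poles, and its Taylor coefficients at $0$ are integers. Hence $P\in\Z[q]$. We have
\[
\prod_{k=2}^m\phi_k(q)^{\lfloor m/k\rfloor}=\prod_{k=1}^m\frac{1-q^k}{1-q},
\]
which equals $m!$ at $q=1$. For $k\geq2$, the value $\phi_k(1)$ is $p$ if $k$ is a power of a prime $p$, and $1$ otherwise. So $\prod_{k=2}^m\phi_k(1)=\ell_m$. Therefore the integer $P(1)$ is $m!\,\ell_m^\kappa\langle\tau_j(a),b\rangle_d$.\qed

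\emph{Proof of Proposition \ref{prop:poles}}. Let $I_\zeta$ be the open and closed part of $I\cK_d$ on which $g$ acts on $L$ by $\zeta$. By compactness, only finitely many of these have nonempty footprint. Automorphisms act trivially on $V$, so Theorem \ref{thm:kaw} gives
\begin{equation}\label{eq:partial}
f(q)=\sum_\zeta\int_{I_\zeta}\frac{\ch(V)\,\mathrm{Td}}{1-q\zeta e^\psi}
=\sum_\zeta\sum_{i\geq0}\frac{(q\zeta)^i}{(1-q\zeta)^{i+1}}\,\gamma_{\zeta,i},\qquad
\gamma_{\zeta,i}=\int_{I_\zeta}(e^\psi-1)^i\,\ch(V)\,\mathrm{Td}.
\end{equation}
The sums are finite for dimension reasons. This proves the first assertion.

1) The integrand of $\gamma_{1,i}$ starts in degree $2i+r+r'$. By \eqref{eq:deg} and Corollary \ref{cor:dim} 1), the locus $g\neq1$ does not contribute when $i\geq j$. The locus $g=1$ is $\cK_d$. It contributes $0$ for $i>j$, and $\langle\tau_j(a),b\rangle_d$ for $i=j$.

2) Let $\zeta$ have order $k\geq2$. We show that $\gamma_{\zeta,i}=0$ if $k>m$ or $i\geq\lfloor m/k\rfloor+\kappa$. In the second case the class
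\[
\eta=(e^\psi-1)^i\,\ev_1^*\ch(A)
\]
starts in degree
\begin{equation}\label{eq:eta}
2i+r\geq2\lfloor m/k\rfloor+2n-1>2(n-1+\lfloor m/k\rfloor).
\end{equation}

We first decompose $I_\zeta$. For $0<l<m$, the eigenvalue of $g$ on the fibre of $\mathcal O(D_l)$ is locally constant on $I\cT_d$. It differs from $1$ exactly when the curve lies in $D_l$ and the corresponding node is unbalanced. Hence $I_\zeta$ is a finite disjoint union of open and closed pieces of two kinds.
\begin{itemize}
\item On the first piece all separating nodes are balanced.
\item Each remaining piece is indexed by a class $e$ with $0<|e|<m$. On it, the unbalanced separating node closest to $z_1$ has class $e$ on the side of $z_1$.
\end{itemize}

The footprint of the first piece consists of stems of order $k$. By Corollary \ref{cor:dim} 2) it is empty if $k>m$. Otherwise its contribution vanishes by that corollary and \eqref{eq:eta}.

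Now consider the piece indexed by $e$. Its whole thickening lies over $D_{|e|}$, so it is an open and closed part of $I(\cK_d|_e)$. By Lemma \ref{lem:split}, it is equivalent to an open and closed part of $I\cK_e\times_MI\cK_{d-e}$. We cut at the first unbalanced separating node, so the first factor is a stem of order $k$. We may therefore replace $I\cK_e$ by its open and closed part $\mathcal S$ whose footprint consists of these stems. By Corollary \ref{cor:dim} 2) for the class $e$, this footprint is empty if $k>m$. In general $\mathcal S$ has virtual dimension at most $2(n-1+\lfloor m/k\rfloor)$.

The class $\eta$ only involves the first marked point, so it is pulled back from $\mathcal S$. Apply Lemma \ref{lem:vanish}, taking for $\theta$ the product of $\ev_2^*\ch(A')\,\mathrm{Td}$ with the locally constant function which is the orientation sign on our piece and $0$ elsewhere. By \eqref{eq:eta}, the contribution vanishes.\qed

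\begin{rmk}\label{rmk:sharp}
Let $M=\C P^n$ with hyperplane class $\sigma$. Let $d$ be $p$ times the class of a line, where $p>2n+1$ is prime. By \cite{Giv}, the invariant $\langle\tau_j(\sigma^{n-\kappa}),1\rangle_d$, with $j$ given by \eqref{eq:deg}, is the coefficient of $\sigma^\kappa$ in $\prod_{k=1}^p(\sigma+k)^{-n-1}$. Its $p$-adic valuation is $-(n+1)-\kappa$. Here $m=(n+1)p$, so $m!$ has valuation $n+1$ and $\ell_m$ has valuation $1$. Thus the integer \eqref{eq:int} is prime to $p$, for every $0\leq\kappa\leq n$.
\end{rmk}

\section{Comparison with the quantum connection}
5.1. \textbf{Givental's formula}. Let $(\,,\,)$ be the Poincar\'e pairing. Define endomorphisms $T_d$ and $R_d$ of $H$ by
\[
(a,T_db)=\sum_{j\geq0}\langle\tau_j(a),b\rangle_d,\qquad(a,R_db)=\langle\tau_0(a),b\rangle_d,
\]
and put $T(x)=1+\sum_dT_dx^{|d|}$. By Gromov compactness, each power of $x$ involves finitely many $d$. The following is due to Givental \cite{Giv}. We recall the argument, to confirm it for the charts of section 2.

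\begin{lemma}\label{lem:giv}
We have $\Pi(x)^{-1}=T(x)$ and $\Pi(x)=\epsilon^{-1}T(-x)^\dagger\epsilon$, where $\dagger$ is the adjoint and $\epsilon=(\sqrt{-1})^{\deg}$.
\end{lemma}
\emph{Proof}. On the universal curve over $\cT_d/G$, consider the rational cohomology class
\[
u^*c_1-m[z_1]+\sum_S\deg(S)\,[S].
\]
Here $S$ runs over the divisors of $\cC$ swept out by a subtree which is cut off by a node and does not contain $z_1$, and $\deg(S)$ is the total degree of that subtree. This class has degree zero on each component of each fibre. The fibres are simply connected, so it is pulled back from the base. Comparing its restrictions to $z_1$ and $z_2$ gives
\[
\ev_1^*c_1+m\psi=\ev_2^*c_1+\sum_{0<l<m}(m-l)[D_l].
\]
Multiply by $\sum_j\psi^j\,\ev_1^*a\;\ev_2^*b$ and integrate. By Lemma \ref{lem:split},
\[
cT_d+m(T_d-R_d)=T_dc+\sum_{0<|e|<m}|d-e|\,T_eR_{d-e}.
\]
The divisor axiom says that $c_1*_x=c+\sum_d|d|R_dx^{|d|}$. Hence
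\begin{equation}\label{eq:T}
x\partial_xT+cT=T\,(c_1*_x).
\end{equation}
It follows that $T^{-1}$ solves \eqref{eq:Pi}. The operators $c$ and $c_1*_x$ are self-adjoint, and $\epsilon^{-1}(c_1*_x)\epsilon=-(c_1*_{-x})$. So \eqref{eq:T} also shows that $\epsilon^{-1}T(-x)^\dagger\epsilon$ solves \eqref{eq:Pi}. Both solutions have constant term $1$, hence equal $\Pi$.\qed

Fix a homogeneous basis of $H$. Since $T$ preserves parity, conjugation by $\epsilon$ only changes the signs of its entries. Theorem \ref{thm:int} and Lemma \ref{lem:giv} then give an integer $C_0\geq1$ such that, for all $m\geq1$,
\begin{equation}\label{eq:den}
C_0\,m!\,\ell_m^n\,\Pi_m\quad\text{and}\quad C_0\,m!\,\ell_m^n\,(\Pi^{-1})_m\quad\text{have integer entries.}
\end{equation}

5.2. \textbf{Proof of Theorem \ref{thm:E}}. 1) The entries of $\Pi$ satisfy the linear system \eqref{eq:Pi}, so each of them satisfies a linear differential equation with polynomial coefficients. The condition on denominators follows from \eqref{eq:den}, because $\ell_m$ divides $\ell_{m+1}$ and $\ell_m\leq4^m$.

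It remains to bound the size of the coefficients. The system \eqref{eq:Pi} has a simple pole at $0$ and no other finite singularity, so $\Pi$ is entire. The coefficient of $x^l$ in $c_1*_x$ raises $\mu$ by $1-l$. Hence $x^\mu(c_1*_x)x^{-\mu}=xK$, and $X=x^\mu\Pi x^{-c}$ satisfies
\begin{equation}\label{eq:X}
x\partial_xX=(\mu-xK)X.
\end{equation}
Gronwall's inequality along rays gives $\|\Pi(x)\|\leq Ce^{C|x|}$. Cauchy's estimate on the circle $|x|=m$ then gives $\|m!\,\Pi_m\|\leq C_1^{m+1}$. The assertion for $\Pi^{-1}$ follows from Lemma \ref{lem:giv}.

2) Let $\mathrm{pr}_l$ be the projection to the eigenspace $\mu=l$. Write $x^\mu\Pi=\sum_{i\geq0}X_ix^i$, so that $X_i=\sum_{l=0}^n\mathrm{pr}_l\Pi_{i-l}$, where terms with negative index are zero. Equation \eqref{eq:X} reads
\[
X_i(i-c)=\mu X_i-KX_{i-1}.
\]
Define
\begin{equation}
Y(y)=\sum_{i\geq0}X_i\,(1-c)(2-c)\cdots(i-c)\,y^i.
\end{equation}
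The recursion shows that $v=Yy^{-c}$ satisfies $(y\partial_y-\mu)v=-yK(y\partial_y+1)v$, which is \eqref{eq:reg}. The matrix $y^{-\mu}Y$ is a power series with constant term $\sum_l\mathrm{pr}_l(1-c)\cdots(l-c)$. This is triangular with diagonal entries $l!$, so $v$ is a fundamental solution.

The $i$-th coefficient of $Y$ is the product of $i!\,X_i$ and $\prod_{k=1}^i(1-c/k)$. Both factors grow at most exponentially. By \eqref{eq:den} and $c^{n+1}=0$, the denominator of each divides a fixed multiple of $\ell_i^n$. The entries of $Y$ satisfy a linear system over $\Q(y)$, so they are $G$-functions.\qed

5.3. \textbf{Proof of Corollary \ref{cor}}. 1) By \eqref{eq:den}, the $m$-th coefficients of $\Pi^{\pm1}$ have $p$-adic valuation at least
\[
-\frac m{p-1}-n\log_pm-v_p(C_0).
\]
This gives the stated radius. In \cite{BPS} one takes $p$ odd and sets $x=\pi t$ with $\pi^{p-1}=-p$. A Frobenius structure with constant term $\Phi_0$ is then $\Pi(\pi t)\,\Phi_0\,\Pi(\pi t^p)^{-1}$, see \cite[section 3]{BPS}. It therefore converges for $|t|_p<1$.

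2) Beukers \cite{Beu} proves the following. Suppose a vector of $E$-functions satisfies a first order linear system over $\overline\Q(x)$, and $\xi\neq0$ is algebraic and not a pole of the system. Then every homogeneous relation over $\overline\Q$ among the values at $\xi$ is the specialization of a homogeneous relation over $\overline\Q[x]$ among the functions. Apply this to the entries of $\Pi$ together with the constant function $1$. By \eqref{eq:Pi}, the only finite pole of their system is $0$.\qed

\begin{rmk}\label{rmk:andre}
Andr\'e \cite{And2} shows that every $E$-function is annihilated by an operator whose formal solutions at infinity are combinations of terms $e^{\nu x}x^\alpha(\log x)^kF(1/x)$, with $\nu\in\overline\Q$, $\alpha\in\Q$ and $F$ a formal power series. This property of differential modules passes to sums, tensor products and subquotients. Theorem \ref{thm:E} therefore implies the exponential type and quasi-unipotence theorem of \cite{Che3}.
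\end{rmk}

\appendix
\section{Splitting a chart at a node}
We prove Lemma \ref{lem:split} by the common thickening argument used for the splitting axiom in \cite{AMS2}, \cite{HS2}. The only analytic input is the gluing theorem behind Theorem \ref{thm:AMS} 1). It gives the local product structure over any smooth equivariant family of nodal curves, for any finite-dimensional perturbation space which makes the linearized operator surjective; see also \cite[Appendix B]{Par}.

Put $m'=|e|$ and $m''=m-m'$. We mark the data of $\cK_e$ and $\cK_{d-e}$ with one and two primes. Let $\tilde B$ be the space of tuples $(\beta,\beta',\beta'',\iota)$ with $\beta\in D_{m'}$, $\beta'\in B_{m'}$ and $\beta''\in B_{m''}$. Here $\iota$ identifies $\cC_\beta$ with the union of $\cC_{\beta'}$ and $\cC_{\beta''}$ along $z_2'=z_1''$, and preserves the remaining marked points and the degrees of all components. The description of $B_m$ in section 2.3 shows that
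\[
\tilde B\to D_{m'}\qquad\text{and}\qquad\tilde B\to B_{m'}\times B_{m''}
\]
are principal bundles for $PGL_{m'+1}\times PGL_{m''+1}$ and $PGL_{m+1}$, respectively.

Let $\tilde\cT$ be the space of solutions over $\tilde B$ of
\[
\bar\partial_Ju+\lambda(w)+\lambda'(w')+\lambda''(w'')=0,
\]
where $u$ has classes $e$ and $d-e$ on the two halves, and the prescribed area on each component. The last two terms are supported on the respective halves. With the group $G\times G'\times G''$ and the section $(w,h,w',h',w'',h'')$, this is a chart after shrinking. We reduce it in two ways.

First, $W$ alone makes the linearized operator surjective. So $(w',w'')$ is locally a projection, and we may pass to its zero set. That set is the pullback to $\tilde B$ of the thickening of $\cK_d|_e$. By polar decomposition in $PGL_{m'+1}\times PGL_{m''+1}$, the map $(h',h'')$ is again locally a projection. Its zero set is a principal $G'\times G''$-bundle over the thickening of $\cK_d|_e$. Dividing by $G'\times G''$ gives $\cK_d|_e$.

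Second, $W'\oplus W''$ alone makes the linearized operator surjective. Indeed, it does so on each half, and evaluation at the node is surjective on the kernels. So we may pass to $w=0$, and then to $h=0$ by polar decomposition in $PGL_{m+1}$. The result is a principal $G$-bundle over $\cT_e\times_M\cT_{d-e}$. Dividing by $G$ gives $\cK_e\times_M\cK_{d-e}$.

Neither reduction changes the underlying stable map or its automorphisms. In all three charts the orientation is the one induced by the complex structure of the base and the complex orientation of $\mathrm{ind}(D_u)$, so the orientations agree.\qed

\end{document}
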